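\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\rH{{\mathrm H}}
\def\rP{{\mathrm P}}
\def\rQ{{\mathrm Q}}
\def\pt{\mathrm{pt}}

\title[Torsion homotopy types and unirational varieties]{Torsion homotopy types\\ and unirational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every simply connected space with finite homotopy groups is, in any prescribed range of degrees, a retract of a smooth projective unirational variety.
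\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over $\bC$, regarded as a complex manifold, and
$$
X\to \rP_nX
$$
its $n$-th Postnikov truncation, which retains the homotopy groups in degrees $\le n$ and the $k$-invariants relating them. Rationally, the possibilities for $\rP_nX$ are limited by Hodge theory, e.g., through formality \cite{DGMS75}. Much less is known about torsion, and to determine what occurs is part of the {\em construction problem} for K\"ahler manifolds \cite{Sim04}. The classical examples are the Godeaux--Serre varieties: for every finite group $G$ and every $n\ge 2$, there is an $X$ such that $\rP_nX$ is homotopy equivalent to $BG\times \bC\bP^\infty$, see \cite{Ser58}, \cite{AH62}.

Assume now that $X$ is unirational. Then $X$ is simply connected \cite{Ser59}, which rules out these examples. Blowing up a projective space imports the cohomology of the center, but with a shift in degree; for instance, it never creates torsion in $\rH^3(X,\bZ)$. Other torsion classes on unirational, or rationally connected, varieties have been found in connection with:
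\begin{itemize}
\item {\em the L\"uroth problem}, see, e.g., \cite{AM72}, \cite{CTO89}, \cite{Aso13}, \cite{Sch19},
\item {\em Noether's problem} \cite{Sal84}, \cite{Bog87}, \cite{Pey08},
\item {\em coniveau filtrations} \cite{OR24}.
\end{itemize}
In particular, unramified cohomology of such varieties can be nonzero in any degree $\ge 2$, by \cite{Aso13} and \cite{Sch19}. Over $\bar{\bF}_p$, there is a birational universality theorem: unramified classes are induced, via rational maps, from quotients of products of projective spaces by finite abelian groups \cite{BT17}. These results concern the function field. On the variety itself, already the nonvanishing of one cohomology operation is delicate. Ottem and Rennemo \cite{OR24} found Fano varieties with a $2$-torsion class in $\rH^3(X,\bZ)$ whose square is nonzero modulo $2$, and thereby answered a question of Voisin \cite[Question 3.1]{Voi22}, see also \cite[Section 7.2]{BO21}.

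This leaves the general questions:
\begin{itemize}
\item Which cohomology operations with finite coefficients act nontrivially on unirational varieties?
\item Does unirationality exclude any configuration of finite homotopy groups and $k$-invariants, other than a nontrivial fundamental group?
\end{itemize}
Since $\pi_2(X)$ is infinite when $\dim(X)>0$, a space $T$ with finite homotopy groups can account only for a part of $X$. We formulate the problem in terms of retracts.

\

\noindent
{\bf Condition (R)} (Realization, for the pair $(T,n)$): There exist a smooth projective unirational variety $X$ and maps
$$
\rP_nT\to \rP_nX\to \rP_nT
$$
whose composition is homotopic to the identity.

\

Our main result determines when this holds:

\begin{theo}
\label{thm:main}
Let $T$ be a connected space with finite homotopy groups, and $n\ge 2$. Condition {\bf (R)} holds for $(T,n)$ if and only if $T$ is simply connected. In this case, one can choose $X$ to be:
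\begin{itemize}
\item defined over $\bQ$, and
\item birational to $V/G$, for a linear representation $V$ of a finite group $G$.
\end{itemize}
\end{theo}

Thus, every cohomology class of degree $\ge 2$ with finite coefficients, on any finite complex, is pulled back from a smooth projective unirational variety. Every nonzero operation on such classes is detected by one of these varieties, see Corollary~\ref{coro:operations}. The finiteness of homotopy groups cannot be omitted, because of formality, and ``unirational'' cannot be replaced by ``stably rational'', because torsion in $\rH_2(X,\bZ)$ obstructs stable rationality \cite{AM72}. Our varieties have very large dimension, and we do not know whether they can be chosen to be Fano.

\

The varieties $V/G$ contain open subsets approximating $BG$. The main difficulty is to extend a map defined on such a subset to a smooth projective model. This leads to a condition on finite groups:

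\

\noindent
{\bf Condition (U)} (Unramifiedness, for a map $\psi:BG\to T$): For every finite $G$-complex $W$ with abelian stabilizers, the composition
$$
EG\times_GW\to BG\stackrel{\psi}{\longrightarrow} T
$$
factors, up to homotopy, through the orbit space $W/G$.

\

This is a homotopical counterpart of Bogomolov's description of the unramified Brauer group of $V/G$ by restrictions to abelian subgroups \cite{Bog87}. Working at one prime $p$, we construct maps $\psi$ which satisfy Condition {\bf (U)} and which admit a section, up to a $p$-local homology equivalence in a given range, see Theorem~\ref{thm:unramified}.

To produce the groups, we run Ganea's construction \cite{Gan65} with cones replaced by acyclic groups, as in the Kan--Thurston theorem \cite{KT76}, \cite{BDH80}, \cite{Mau81}. Quillen's vanishing theorem \cite{Qui72} supplies finite groups for this purpose, so that all intermediate groups are virtually free. Their actions on trees then give control over abelian subgroups and normalizers, see Proposition~\ref{prop:thin}. This step is a finite analog of Gromov's hyperbolization \cite{Gro87}; compare also the theorem of Wilton and Zalesskii \cite{WZ17} that profinite completions of hyperbolic virtually special groups do not contain $\bZ_p^2$.

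\section{Generalities}
\label{sect:gene}

\subsection*{Notation}

Spaces have the homotopy type of CW complexes. Fibers, pullbacks, and pushouts of spaces are taken in the homotopical sense, and the relative homology of a map is defined via its mapping cylinder. A space is {\em $m$-truncated} if its homotopy groups vanish in degrees $>m$. It is {\em $\pi$-finite} if it is $m$-truncated for some $m$, has finitely many components, and has finite homotopy groups.

For a finite group $G$, a {\em $G$-complex} is a simplicial complex with a $G$-action such that the stabilizer of each simplex fixes it pointwise. For a $G$-space $W$, we put
$$
W_{hG}:=EG\times_GW.
$$
Subgroups of profinite groups are closed, and homomorphisms between profinite groups are continuous.

Until the proof of Theorem~\ref{thm:main}, we fix a prime $p$ and an integer $N\ge 2$, and write
$$
R:=\bZ_{(p)}.
$$

\subsection*{Acyclic maps}

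\begin{defi}
A map $Y'\to Y$ is {\em $N$-acyclic} if
$$
\rH_i(Y,Y';L)=0,\quad i\le N,
$$
for every local system $L$ of $R$-modules on $Y$.

A map $Y\to B$ {\em lifts weakly} along $q:E\to B$ if there is an $N$-acyclic map $Y'\to Y$ such that $Y'\to B$ factors through $q$, up to homotopy. We say that $q$ is {\em $N$-split} if the identity of $B$ lifts weakly along $q$.
\end{defi}

No finiteness is required of $Y'$. Clearly, $N$-acyclic maps are $N$-split, and if a composition $q\circ q'$ is $N$-split, then so is $q$.

\begin{lemm}
\label{lemm:formal}
We have the following properties:
\begin{enumerate}
\item $N$-connected maps are $N$-acyclic. Compositions and pullbacks of $N$-acyclic maps are $N$-acyclic.
\item A map of diagrams
$$
(Y_1'\leftarrow Y_0'\to Y_2')\longrightarrow (Y_1\leftarrow Y_0\to Y_2)
$$
which is $N$-acyclic on each term induces an $N$-acyclic map of pushouts $Y'\to Y$.
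\item If $q:E\to B$ is $N$-split, then every map $Y\to B$ lifts weakly along $q$. Compositions of $N$-split maps are $N$-split.
\item If $B$ is a CW complex and the inclusion of its $N$-skeleton lifts weakly along $q$, then $q$ is $N$-split.
\end{enumerate}
\end{lemm}

\begin{proof}
An $N$-connected map is equivalent to an attachment of cells of dimension $>N$. Compositions are handled by the exact sequence of a triple. If $Z\to Y$ is a fibration with fibers $F$, and $Z'$ is its pullback to $Y'$, we use the spectral sequence
$$
\rH_a(Y,Y';\rH_b(F;L))\Rightarrow \rH_{a+b}(Z,Z';L).
$$
This proves (1). Assertion (2) follows from the Mayer--Vietoris sequence
$$
\rH_i(Y_1,Y_1';L)\oplus \rH_i(Y_2,Y_2';L)\to \rH_i(Y,Y';L)\to \rH_{i-1}(Y_0,Y_0';L).
$$
For (3), choose an $N$-acyclic map $B'\to B$ with a lift $B'\to E$. Its pullback to $Y$ gives a weak lift of $Y\to B$. If $E'\to E$ is also $N$-split, then $B'\to E$ lifts weakly along it, so that $E'\to B$ is $N$-split, by (1). Finally, (4) follows from (1).
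\end{proof}

\subsection*{Acyclic groups}

\begin{lemm}
\label{lemm:quillen}
Every finite group embeds into a finite group $C$ such that $BC\to \pt$ is $N$-acyclic.
\end{lemm}

\begin{proof}
By \cite[Theorem 6]{Qui72}, for all $r$ one has
$$
\rH^i(\mathrm{GL}_r(\bF_{p^d}),\bF_p)=0,\quad 0<i<d(p-1).
$$
Take $d>N$, and embed the group into $C=\mathrm{GL}_r(\bF_{p^d})$ via the regular representation. For $0<i\le N$, the group $\rH_i(C,\bZ)$ is finite, of order prime to $p$. The claim follows from the universal coefficient theorem.
\end{proof}

\subsection*{Virtually free groups}

Let $\Gamma$ be the fundamental group of a finite connected graph of finite groups, and $\hat{\Gamma}$ its profinite completion. We will use the following facts:
\begin{itemize}
\item[(F1)] $\Gamma$ is finitely generated and has a free normal subgroup of finite index \cite[II.2.6]{Ser80}.
\item[(F2)] $\Gamma$ is {\em good}: for every finite $\Gamma$-module $M$, inflation gives an isomorphism
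$$
\varinjlim_{\Delta} \rH^*(\Gamma/\Delta,M)\cong \rH^*(\Gamma,M),
$$
where $\Delta$ runs over normal subgroups of finite index acting trivially on $M$, see \cite[I.2.6]{Ser97} and \cite[Section 3]{GJZ08}.
\item[(F3)] $\hat{\Gamma}$ acts on a profinite tree, and the stabilizers of vertices, respectively of edges, are the conjugates of the vertex groups, respectively of the edge groups. Every finite subgroup fixes a vertex, and a subgroup fixing two distinct vertices fixes an edge, see \cite[Sections 2 and 3]{ZM88} or \cite[Chapters 4 and 6]{Rib17}.
\item[(F4)] Pro-$p$ subgroups of free profinite groups are free pro-$p$ groups. A free pro-$p$ group with a nontrivial procyclic normal subgroup is isomorphic to $\bZ_p$, see \cite[Chapters 7 and 8]{RZ10}.
\end{itemize}

\begin{lemm}
\label{lemm:good}
Every map from $B\Gamma$ to a connected $\pi$-finite space $T$ factors, up to homotopy, through $BG$, for some finite quotient $G$ of $\Gamma$.
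\end{lemm}

\begin{proof}
We ascend the Postnikov tower of $T$. The claim is clear for $\rP_1T$. Let $m\ge 2$, and suppose that $B\Gamma\to \rP_{m-1}T$ factors through $BG$. The pullback of $\rP_mT\to \rP_{m-1}T$ to $BG$ is a fibration with fiber $K(M,m)$, for a finite $G$-module $M$. The given map defines a section $s$ of its pullback to $B\Gamma$.

The obstruction to a section over $BG$ lies in $\rH^{m+1}(G,M)$ and vanishes on $\Gamma$. By (F2), after passing to a larger finite quotient, there is a section $s'$ over $BG$. Homotopy classes of sections form a torsor under $\rH^m(-,M)$, compatibly with pullback. By (F2) again, after enlarging $G$, we can modify $s'$ so that its pullback to $B\Gamma$ is homotopic to $s$. This gives the factorization for $\rP_mT$.
\end{proof}

\section{Approximation by finite groups}
\label{sect:approx}

\subsection*{Attaching cells}

Let $T$ be a connected CW complex with base point $t$ and skeleta $T^{(k)}$. Consider the following data:
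\begin{itemize}
\item a finite group $G$ and a map $q:BG\to T$, with fiber $F$ over $t$;
\item finitely many finite groups $A_j$, $j\in J$, and an $N$-split map
$$
F':=\bigsqcup_{j\in J}BA_j\to F;
$$
\item a finite group $C$ as in Lemma~\ref{lemm:quillen}, containing all $A_j$.
\end{itemize}
We have maps from $F'$ to $BG$ and to $BC$, and we form the pushout of
\begin{equation}
\label{eqn:pushout}
BG\times BC\longleftarrow F'\longrightarrow BC.
\end{equation}
The set $J$ is nonempty, and both maps are injective on the fundamental group of each component. Hence the pushout is $B\Gamma$, where $\Gamma$ is the fundamental group of a graph of groups with two vertex groups, $G\times C$ and $C$, and with edge groups $A_j$, see \cite[Theorem 1B.11]{Hat02}. We define
$$
q^+:B\Gamma\to T
$$
by $q\circ \mathrm{pr}_1$ on the left term of \eqref{eqn:pushout}, by the constant map to $t$ on the right term, and by the tautological nullhomotopy of $F\to T$ on the cylinder over $F'$.

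\begin{prop}
\label{prop:cells}
If the inclusion of $T^{(k)}$ lifts weakly along $q$, then the inclusion of $T^{(k+1)}$ lifts weakly along $q^+$.
\end{prop}

\begin{proof}
Put $Y=T^{(k)}$. Then $T^{(k+1)}$ is the pushout of $Y\leftarrow S\to D$, where $D$ is the discrete set of centers of the $(k+1)$-cells and $S$ is the disjoint union of their boundary spheres. Choose an $N$-acyclic map $Y'\to Y$, a map $Y'\to BG$, and a homotopy between the two resulting maps $Y'\to T$. Put
$$
S':=S\times_YY'.
$$
Join each point of $D$ to $t$ by a path. The chosen homotopy, followed by the radii of the cells and by these paths, is a nullhomotopy of $S'\to BG\to T$. In other words, it defines a map $S'\to F$. By Lemma~\ref{lemm:formal}(3), there is an $N$-acyclic map $S''\to S'$ with a lift $S''\to F'$.

Using the composition $S''\to F'\to BC$, we obtain a diagram
$$
\xymatrix{
Y & S\ar[l]\ar[r] & D\\
Y'\times BC\ar[u]\ar[d] & S''\ar[l]\ar[r]\ar[u]\ar[d] & D\times BC\ar[u]\ar[d]\\
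BG\times BC & F'\ar[l]\ar[r] & BC.
}
$$
It can be made strictly commutative by replacing $Y'\to Y$ and $F'\to F$ with fibrations. Let $Y^+$ be the pushout of the middle row. The three upward maps are $N$-acyclic, by Lemma~\ref{lemm:formal}(1), and thus so is
$$
Y^+\to T^{(k+1)},
$$
by Lemma~\ref{lemm:formal}(2). The downward maps give $Y^+\to B\Gamma$. By the definition of $S'\to F$, its composition with $q^+$ traverses, on the cylinder over $S''$, the chosen homotopy, the radii, and the paths to $t$. Contracting the first and the last of these segments deforms it into the composition $Y^+\to T^{(k+1)}\subset T$.
\end{proof}

\subsection*{Spaces with finite homotopy groups}

\begin{prop}
\label{prop:finite}
For every connected $\pi$-finite space $T$ there exist a finite group $G$ and an $N$-split map $BG\to T$.
\end{prop}

\begin{proof}
We may assume that $T$ is an $m$-truncated CW complex, and argue by induction on $m$. The case $m=1$ is trivial. Let $m\ge 2$. We construct finite groups $G_k$ and maps
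$$
q_k:BG_k\to T
$$
along which $T^{(k)}$ lifts weakly, starting with $G_0=1$.

The fiber of $q_k$ is $\pi$-finite and $(m-1)$-truncated. The induction hypothesis, applied to its components, provides the data required in \eqref{eqn:pushout}. By Proposition~\ref{prop:cells}, $T^{(k+1)}$ lifts weakly along $q_k^+:B\Gamma\to T$. By Lemma~\ref{lemm:good}, $q_k^+$ factors through a map $q_{k+1}:BG_{k+1}\to T$, with $G_{k+1}$ finite. Finally, $q_N$ is $N$-split, by Lemma~\ref{lemm:formal}(4).
\end{proof}

\section{Thin homomorphisms}
\label{sect:thin}

We now cover a given finite group by another one, in a way which collapses abelian $p$-subgroups to cyclic groups and is nevertheless $N$-split.

\subsection*{Normalizers of cyclic subgroups}

\begin{defi}
A homomorphism $f:G\to Q$ from a profinite group to a finite group is {\em thin} if:
\begin{itemize}
\item[(T1)] every element of order $p$ lies in $\ker(f)$, and
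\item[(T2)] whenever a pro-$p$ subgroup $H\subseteq G$ has a procyclic normal subgroup $Z$ with $f(Z)\neq 1$, the group $f(H)$ is cyclic or is generated by elements of order $p$.
\end{itemize}
\end{defi}

The trivial homomorphism is thin, and so is the composition $f\circ f'$ of a thin $f$ with an arbitrary $f'$. The second alternative in (T2) is needed only for $p=2$.

\subsection*{Graphs of finite groups}

\begin{lemm}
\label{lemm:thin}
Let $\Gamma$ be the fundamental group of a finite connected graph of finite groups, and $f:\Gamma\to Q$ a homomorphism to a finite group which is trivial on the edge groups and thin on the vertex groups. Then $f$ factors through a thin homomorphism $G\to Q$, for some finite quotient $G$ of $\Gamma$.
\end{lemm}

\begin{proof}
We first show that the extension $f:\hat{\Gamma}\to Q$ is thin.

\

\noindent
{\em Step 1.} By (F3), an element of order $p$ is conjugate into a vertex group. This gives (T1).

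Let $Z\subset\hat{\Gamma}$ be a finite subgroup with $f(Z)\neq 1$. It fixes no edge of the tree, since the edge stabilizers lie in $\ker(f)$. By (F3), it fixes exactly one vertex, and this vertex is then fixed by the normalizer of $Z$. Thus the normalizer is conjugate into a vertex group. This proves (T2) when $Z$ is finite. It also shows:
\begin{equation}
\label{eqn:torsion}
\text{elements of finite order with infinite centralizer lie in $\ker(f)$.}
\end{equation}

\

\noindent
{\em Step 2.} Let $Z\subseteq H$ be as in (T2), with $Z\cong\bZ_p$. By (F1), there is an open normal subgroup $U\subseteq \hat{\Gamma}$ which is a free profinite group. The pro-$p$ group $H\cap U$ has the nontrivial procyclic normal subgroup $Z\cap U$. By (F4), we have $H\cap U\cong \bZ_p$, so that $Z$ has finite index in $H$. Let
$$
H^+\subseteq H
$$
be the centralizer of $Z$. By \eqref{eqn:torsion}, all elements of finite order in $H^+$ lie in $\ker(f)$.

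Suppose that $H^+=H$. Then the center of $H$ has finite index, and $[H,H]$ is finite, by Schur's theorem. The quotient $H/[H,H]$ is the product of $\bZ_p$ and a finite group. Hence $H$ is an extension of $\bZ_p$ by a finite normal subgroup. The latter lies in $\ker(f)$, and $f(H)$ is cyclic.

Otherwise, $H/H^+$ is a nontrivial finite $p$-subgroup of $\bZ_p^\times$. Then $p=2$, and every $x\in H\setminus H^+$ acts on $Z$ by $-1$. Some positive power of $x$ lies in $Z$; it commutes with $x$, and is therefore trivial. Thus $x^2$ is an element of finite order in $H^+$, and $f(x)^2=1$. Since such elements $x$ generate $H$, we obtain (T2).

\

\noindent
{\em Step 3.} Consider the finite quotients $G$ of $\Gamma$ through which $f$ factors. For each of them, let $\Xi(G)$ be the disjoint union of
\begin{itemize}
\item the set of $g\in G$ with $g^p=1$ and $f(g)\neq 1$, and
\item the set of pairs $Z\subseteq H$ of subgroups of $G$ violating (T2).
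\end{itemize}
Taking images turns these finite sets into a cofiltered inverse system. A point of its limit would violate (T1) or (T2) for $\hat{\Gamma}$. So the limit is empty, and hence $\Xi(G)$ is empty for some $G$.
\end{proof}

\subsection*{Existence of thin covers}

\begin{prop}
\label{prop:thin}
For every finite group $Q$ there exist a finite group $G$ and a thin surjection $G\to Q$ such that $BG\to BQ$ is $N$-split.
\end{prop}

\begin{proof}
We construct finite groups $G_k$ and thin homomorphisms
$$
f_k:G_k\to Q
$$
such that the $k$-skeleton of $BQ$ lifts weakly along $Bf_k$, starting with $G_0=1$.

The fiber $F$ of $Bf_k$ is a finite disjoint union of classifying spaces of finite groups, so we may take $F'=F$ in \eqref{eqn:pushout}. The resulting map $B\Gamma\to BQ$ is induced by a homomorphism $f:\Gamma\to Q$. On the vertex group $G_k\times C$, it is conjugate to $f_k\circ \mathrm{pr}_1$, and thus thin. It is trivial on the vertex group $C$, and hence on all edge groups. Lemma~\ref{lemm:thin} provides a finite quotient $G_{k+1}$ of $\Gamma$ and a thin homomorphism $f_{k+1}$. The $(k+1)$-skeleton lifts weakly along $Bf_{k+1}$, by Proposition~\ref{prop:cells}.

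By Lemma~\ref{lemm:formal}(4), $Bf_N$ is $N$-split. Let $Y\to BQ$ be an $N$-acyclic map factoring through $BG_N$. Taking homology with coefficients in $R[Q]$, we see that the induced $Q$-cover of $Y$ is connected. Then so is the induced $Q$-cover of $BG_N$, i.e., $f_N$ is surjective.
\end{proof}

\section{Descent to orbit spaces}
\label{sect:descent}

In this section, $T$ is a simply connected $\pi$-finite space whose homotopy groups are $p$-groups. We define $\lambda$ by
$$
p^\lambda=\prod_{i\ge 2}|\pi_i(T)|.
$$

\subsection*{Cyclic Sylow subgroups}

\begin{lemm}
\label{lemm:null}
Let
$$
G_\lambda\to\cdots\to G_1\to G_0
$$
be homomorphisms of finite groups satisfying {\rm (T1)}, and let $BG_0\to T$ be any map. If $M\subseteq G_\lambda$ has cyclic Sylow $p$-subgroups, then the induced map $BM\to T$ is nullhomotopic.
\end{lemm}

\begin{proof}
Let $S$ be a Sylow $p$-subgroup of $M$, and let $S_i\subseteq M_i$ be the images of $S\subseteq M$ in $G_i$. Then $S_i$ is a cyclic Sylow $p$-subgroup of $M_i$. We claim that
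\begin{equation}
\label{eqn:inflation}
\rH^r(M_{i-1},\bF_p)\to \rH^r(M_i,\bF_p)\quad\text{is zero, for $r\ge 2$.}
\end{equation}
Since restriction to a Sylow subgroup is injective, it suffices to check this for $S_i\to S_{i-1}$, and we may assume that $S_{i-1}\neq 1$. Every class of degree $\ge 2$ on $S_{i-1}$ is a multiple of the reduction of $c_1(\chi)$, where $\chi$ is a faithful character. By (T1), the pullback of $\chi$ to $S_i$ is not faithful, so it is the $p$-th power of a character. This proves \eqref{eqn:inflation}.

Refine the Postnikov tower of $T$ to a tower of fibrations
$$
T=T_\lambda\to\cdots\to T_1\to T_0=\pt,
$$
where $T_i\to T_{i-1}$ has fiber $K(\bZ/p,r_i)$, with $r_i\ge 2$. If $BM_{i-1}\to T_{i-1}$ is nullhomotopic, then $BM_{i-1}\to T_i$ factors through this fiber, and $BM_i\to T_i$ is nullhomotopic, by \eqref{eqn:inflation}. We conclude by induction on $i$.
\end{proof}

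\subsection*{The singular locus}

Let
\begin{equation}
\label{eqn:three}
G\to G''\to G'\to Q
\end{equation}
be thin homomorphisms of finite groups. For a subgroup $H\subseteq G$, we write $H''$, $H'$, and $\bar{H}$ for its images in $G''$, $G'$, and $Q$. Let $W$ be a finite $G$-complex with abelian stabilizers $G_\sigma$, and
$$
\Sigma\subseteq W
$$
the $G$-invariant subcomplex formed by the simplices $\sigma$ such that $p$ divides the order of $\bar{G}_\sigma$.

\begin{lemm}
\label{lemm:components}
Let $M\subseteq G$ be the stabilizer of a connected component of $\Sigma$. Then $\bar{M}$ has cyclic Sylow $p$-subgroups.
\end{lemm}

\begin{proof}
For a simplex $\sigma$ of $\Sigma$, let $A_\sigma$ be the Sylow $p$-subgroup of the abelian group $G_\sigma$. Since $\bar{A}_\sigma\neq 1$, property (T2) for $G\to G''$ applies to $A_\sigma$. The group $A_\sigma''$ is not generated by elements of order $p$, as otherwise $A'_\sigma$ would be trivial, by (T1). Hence $A''_\sigma$ is cyclic. Put
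$$
Z_\sigma:=\ker(A''_\sigma\to Q).
$$
Its image in $G'$ is the kernel of $A'_\sigma\to Q$, which is nontrivial, by (T1).

Let $\tau$ be a face of $\sigma$. Then $A''_\sigma$ is a subgroup of $A''_\tau$ which is not contained in $Z_\tau$. The subgroups of a cyclic $p$-group are totally ordered, so $A''_\sigma$ contains $Z_\tau$, and
$$
Z_\sigma=A''_\sigma\cap Z_\tau=Z_\tau.
$$
Thus $Z_\sigma$ takes a single value $Z$ on the given component of $\Sigma$.

The assignment $\sigma\mapsto Z_\sigma$ is equivariant with respect to conjugation, and $G_\sigma\subseteq M$ for every simplex $\sigma$ of the component. It follows that $Z$ is a cyclic normal $p$-subgroup of $M''$. Let $H$ be a Sylow $p$-subgroup of $M''$. It contains $Z$, and (T2) for $G''\to G'$ shows that the image of $H$ in $G'$ is cyclic or is generated by elements of order $p$. In the second case, the image of $H$ in $Q$ is trivial, by (T1). So this image is cyclic in both cases, and it is a Sylow $p$-subgroup of $\bar{M}$.
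\end{proof}

\subsection*{The main result}

\begin{theo}
\label{thm:unramified}
There exist a finite group $G$ and an $N$-split map
$$
\psi:BG\to T
$$
satisfying Condition {\bf (U)}.
\end{theo}

\begin{proof}
We first construct $\psi$, and then verify the condition.

\

\noindent
{\em Step 1.} Proposition~\ref{prop:finite} gives an $N$-split map $BG_0\to T$. Applying Proposition~\ref{prop:thin} repeatedly, we obtain thin surjections of finite groups
$$
G:=G_{\lambda+3}\to G_{\lambda+2}\to\cdots\to G_0,
$$
which induce $N$-split maps of classifying spaces. The composition $\psi:BG\to T$ is $N$-split, by Lemma~\ref{lemm:formal}(3). We put $Q:=G_\lambda$, and use the first three homomorphisms as in \eqref{eqn:three}.

\

\noindent
{\em Step 2.} Let $W$ be a finite $G$-complex with abelian stabilizers, and $\Sigma$ as above. Put
$$
K:=\ker(G\to Q),\quad \bar{W}:=W/K,\quad \bar{\Sigma}:=\Sigma/K.
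$$
The group $Q$ permutes the cells of $\bar{W}$, with stabilizers $\bar{G}_\sigma$, and $\bar{W}/Q=W/G$. The map $W_{hG}\to T$ induced by $\psi$ factors through
$$
\varphi:\bar{W}_{hQ}\to BQ\to T,
$$
compatibly with the projections to $W/G$. It suffices to factor $\varphi$ through $W/G$.

\

\noindent
{\em Step 3.} Each component of $\bar{\Sigma}$ is the image of a component of $\Sigma$. If the latter has stabilizer $M$, then the former has stabilizer $\bar{M}$. Therefore, on each component of $\bar{\Sigma}_{hQ}$, the map $\varphi$ factors through $B\bar{M}\to T$, for some $M$ as in Lemma~\ref{lemm:components}. By Lemma~\ref{lemm:null}, it is nullhomotopic there. After a homotopy, $\varphi$ descends to a pointed map
$$
\bar{\varphi}:\bar{W}_{hQ}/\bar{\Sigma}_{hQ}\to T.
$$
As usual, collapsing the empty set means adding a base point.

\

\noindent
{\em Step 4.} Consider the projection
$$
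\rho:\bar{W}_{hQ}/\bar{\Sigma}_{hQ}\to (W/G)/(\Sigma/G),
$$
and filter both sides by the skeleta of $\bar{W}$. On successive quotients, $\rho$ is a wedge of maps
$$
S^k\wedge (B\bar{G}_\sigma)_+\to S^k,
$$
one for each orbit of $k$-simplices $\sigma$ outside of $\Sigma$. These groups $\bar{G}_\sigma$ have order prime to $p$. Hence $\rho$ induces an isomorphism in cohomology with coefficients in any finite abelian $p$-group, in particular, in $\pi_i(T)$. As $T$ is simply connected, all obstructions to extending $\bar{\varphi}$ over the mapping cylinder of $\rho$ vanish. We obtain a map
$$
W/G\to (W/G)/(\Sigma/G)\to T,
$$
through which $\varphi$ factors, up to homotopy.
\end{proof}

\section{Unirational varieties}
\label{sect:unirational}

\subsection*{Models with abelian stabilizers}

Let $V$ be a faithful representation of a finite group $G$, and
$$
V^\circ:=V\setminus\bigcup_{g\neq 1}V^g
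$$
the locus where the action is free. The following is well known, see, e.g., \cite{Bat00}; we use the compactification of \cite{DCP95}.

\begin{lemm}
\label{lemm:abelian}
There is a smooth projective $G$-variety $W$ with abelian stabilizers which contains $V^\circ$ as a dense $G$-invariant open subset. If $V$ is defined over $\bQ$, then so is $W$.
\end{lemm}

\begin{proof}
Consider the product of projective spaces of lines
$$
\Pi:=\prod_{1\neq K\subseteq G}\bP(V/V^K),
$$
over all nontrivial subgroups. The group $G$ acts on $\Pi$, permuting the factors by conjugation. Suppose that $H\subseteq G$ fixes a point and that $K=[H,H]$ is nontrivial. Then $H$ preserves a line in $V/V^K$, and $K$ acts trivially on this line. This is impossible, as $V/V^K$ has no nonzero $K$-invariant vectors. So all stabilizers on $\Pi$ are abelian.

The projections define an equivariant morphism $V^\circ\to \Pi$. Take the closure of its graph in $\bP(V\oplus\bC)\times \Pi$, and let $W$ be its functorial resolution, which is equivariant, projective, and an isomorphism over the smooth locus \cite[Chapter 3]{Kol07}. Since $W$ maps equivariantly to $\Pi$, its stabilizers are abelian.
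\end{proof}

\subsection*{Sections}

\begin{lemm}
\label{lemm:section}
Let $T$ be a simply connected $n$-truncated space whose homotopy groups are finite $p$-groups, and assume that $N\ge n+1$. Let $u:X\to T$ be an $N$-split map from a simply connected space. Then the induced map $\rP_nX\to T$ has a section, up to homotopy.
\end{lemm}

\begin{proof}
Let
$$
\ell:\rP_nX\to L
$$
be the localization at $p$, see \cite{HMR75}. The space $L$ is simply connected and $n$-truncated, and its homotopy groups are $R$-modules. Since $T$ is $p$-local, $u$ factors through a map $v:L\to T$.

Choose an $N$-acyclic map $Y\to T$ with a lift $Y\to X$. By the universal coefficient theorem,
$$
\rH^i(T,Y;A)=0,\quad i\le n+1,
$$
for every $R$-module $A$. Obstruction theory shows that $Y\to L$ extends to a map $s:T\to L$. It also shows that $v\circ s$ is homotopic to the identity, since these two maps are homotopic on $Y$.

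It remains to lift $s$ along $\ell$. The fiber $\Phi$ of $\ell$ is connected. Its homotopy groups are abelian, and are extensions built from the kernels and cokernels of the maps $\pi_i(X)\to\pi_i(X)\otimes R$. Thus they are torsion groups without $p$-torsion. Being a map of simply connected spaces, $\ell$ has a Moore--Postnikov tower of principal fibrations \cite[Theorem 4.71]{Hat02}, and the obstructions to lifting $s$ lie in
$$
\rH^{i+1}(T,\pi_i(\Phi)),\quad 1\le i\le n.
$$
These groups vanish, because the reduced integral homology groups of $T$ are finite $p$-groups.
\end{proof}

\subsection*{Realization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If Condition {\bf (R)} holds, then $\pi_1(T)$ is a retract of $\pi_1(X)$, which is trivial \cite{Ser59}.

Conversely, let $T$ be simply connected. We may replace $T$ by $\rP_nT$. Then $T$ is the product of its localizations at finitely many primes \cite{HMR75}. All assertions of the theorem are compatible with finite products, so we may assume that the homotopy groups of $T$ are $p$-groups.

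Put $N=n+1$, and let $\psi:BG\to T$ be as in Theorem~\ref{thm:unramified}. Let $V$ be the sum of $N$ copies of the regular representation of $G$, and $W$ as in Lemma~\ref{lemm:abelian}. Choose a projective resolution
$$
X\to W/G,
$$
over $\bQ$, which is an isomorphism over the smooth locus. Then $X$ contains
$$
X^\circ:=V^\circ/G
$$
as a dense open subset. Hence $X$ is unirational, and simply connected.

By \cite{Ill78}, the compact $G$-manifold $W$ has the structure of a finite $G$-complex. Condition {\bf (U)} provides a map $W/G\to T$, and thus
$$
u:X\to T.
$$
The action on $V^\circ$ is free, so that $V^\circ_{hG}\to X^\circ$ is a homotopy equivalence. Therefore, the restriction of $u$ to $X^\circ$ is homotopic to
\begin{equation}
\label{eqn:open}
X^\circ\to BG\stackrel{\psi}{\longrightarrow}T,
\end{equation}
where the first map classifies the cover $V^\circ\to X^\circ$.

The fiber of this first map is $V^\circ$. It is the complement of finitely many linear subspaces of complex codimension $\ge N$, and is $(2N-2)$-connected. By Lemma~\ref{lemm:formal}, the composition \eqref{eqn:open} is $N$-split, and hence so is $u$. Lemma~\ref{lemm:section} gives the required section of $\rP_nX\to T$.
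\end{proof}

\subsection*{Cohomology operations}

\begin{coro}
\label{coro:factor}
Every map from a finite CW complex $Y$ to a simply connected $\pi$-finite space $T$ factors, up to homotopy, through a smooth projective unirational variety.
\end{coro}

\begin{proof}
Choose $n\ge \max\{2,\dim(Y)\}$ such that $T$ is $n$-truncated, and apply Theorem~\ref{thm:main}. The composition $Y\to T\to \rP_nX$ lifts to $X$, since $X\to \rP_nX$ is $(n+1)$-connected.
\end{proof}

\begin{coro}
\label{coro:operations}
Let $Y$ be a finite CW complex, and
$$
y_j\in \rH^{d_j}(Y,A_j),\quad d_j\ge 2,\quad j=1,\ldots,r,
$$
classes with finite coefficients. Let $\Theta_1,\ldots,\Theta_s$ be cohomology operations in $r$ variables, with values in degrees $\ge 3$ and with finite coefficients, which vanish on $(y_1,\ldots,y_r)$. Then there exist a smooth projective unirational variety $X$, a map $h:Y\to X$, and classes $x_j\in\rH^{d_j}(X,A_j)$ such that
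$$
h^*x_j=y_j,\quad \Theta_l(x_1,\ldots,x_r)=0,\quad \text{for all $j,l$.}
$$
\end{coro}

\begin{proof}
The operations define a map from $\prod_jK(A_j,d_j)$ to a $2$-connected product of Eilenberg--MacLane spaces. Its fiber $T$ is simply connected and $\pi$-finite, and the map defined by the $y_j$ lifts to $T$. Apply Corollary~\ref{coro:factor}.
\end{proof}

Any operation which is nonzero on the $y_j$ remains nonzero on the $x_j$. Similarly, if a triple Massey product of the $y_j$ is defined and does not contain zero, we can arrange the same for the $x_j$. We give one example, involving the Milnor operations $\rQ_0,\rQ_1$.

\begin{coro}
\label{coro:cobordism}
For every prime $p$ and every $d\ge 3$, there exist a smooth projective unirational variety $X$ and a class $\alpha\in \rH^d(X,\bZ)$ of order $p$ which does not lift to complex cobordism.
\end{coro}

\begin{proof}
Let $a_1,\ldots,a_{d-1}$ be a basis of $\rH^1((\bZ/p)^{d-1},\bF_p)$, and $y=a_1\cdots a_{d-1}$. The Milnor operations are graded derivations. Writing $b_i=\rQ_0a_i$, we have $\rQ_1a_i=b_i^p$ and $\rQ_1b_i=0$, so that
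$$
\rQ_1\rQ_0y=\sum_{i\neq j}\pm\, b_ib_j^p\prod_{k\neq i,j}a_k\neq 0.
$$
Apply Corollary~\ref{coro:operations} to the class $y$ on a finite skeleton of $B(\bZ/p)^{d-1}$ of sufficiently large dimension, and let $\alpha$ be the integral Bockstein of the resulting class on $X$. Then $\rQ_1$ is nonzero on the reduction of $\alpha$, whereas it annihilates all classes coming from complex cobordism \cite{Tot97}.
\end{proof}

For even $d$, such a class is not algebraic \cite{AH62}, \cite{Tot97}. For $d=3,4$, it is not of strong coniveau $\ge 1$ in the sense of \cite{BO21}. Indeed, integral classes of degree $\le 2$ lift to complex cobordism, and so do their pushforwards along morphisms of smooth projective varieties. For $p=2$ and $d=3$, this is the obstruction exhibited on Fano varieties in \cite{OR24}.

\end{document}
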